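\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{pro}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SD}{\mathrm{SDiff}_c(\Omega)}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{\bf Divergence operator, Poincar\'e inequalities and incompressible flows on arbitrary bounded domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We characterize the bounded domains of $\R^n$ in which every rearrangement of an incompressible fluid can be carried out with finite kinetic energy. They are the domains on which $\dv u=f$, $u\cdot\nu=0$ has an $L^2$ solution for every bounded $f$ of mean zero, that is, those which support the $(1,2)$-Poincar\'e inequality. This holds for Brenier's generalized flows and for flows that are smooth before the final time. It extends to all $L^p$ norms with $1\le p<\infty$. On every bounded domain we determine the least energy of each rearrangement, up to constants independent of the domain. When Lebesgue measure is doubling on the domain, we deduce that the sharp form of Shnirelman's inequality is equivalent to the Poincar\'e inequality on balls.
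\end{abstract}

\noindent{\small{\bf AMS numbers 2020:} Primary 46E35, 76B75. Secondary 35F15, 49Q22, 58D05.}

\tableofcontents

\section{Introduction}

Fix $n\ge2$ and a nonempty bounded connected open set $\Omega\subset\R^n$, with no assumption on $\partial\Omega$. Fill $\Omega$ with an incompressible fluid. Is there a constant $C$ such that every measure-preserving map of $\Omega$ is produced, in unit time, by the flow of a divergence-free field $v$ with
\[
\int_0^1\!\!\int_\Omega|v(t,x)|^2\,dx\,dt\le C\ ?
\]
The variational approach to the Euler equations starts from this question. Ideal flows are geodesics for this action \cite{Ar}, and one cannot look for a shortest path before knowing that some path has finite action.

Shnirelman \cite{Sh1,Sh2} gave a positive answer for volume-preserving diffeomorphisms of the cube when $n\ge3$. He bounded the geodesic distance by a power of the $L^2$ distance; see \cite[Chapter IV]{AK} for an account that also discusses compact manifolds. Schiffer and Zizza \cite{SZ1} obtained the sharp power $1$ on the cube. In \cite{SZ2} they treated the square, with flows that may be singular at the final time. Brenier \cite{Br} introduced generalized flows, in which particles may split, and found such flows of bounded action on the torus. This property passes to measure-preserving Lipschitz images \cite[Theorem 3.3]{AF}. We know of no earlier necessary and sufficient condition on $\Omega$ for any of these statements.

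The corresponding linear problem is understood on all domains. It prescribes a change of density, instead of the destination of each particle, and reads
\begin{equation}\label{div}
\dv u=f\ \text{ in }\Omega,\qquad u\cdot\nu=0\ \text{ on }\partial\Omega .
\end{equation}
Extending the construction of \cite{ADM} for John domains, Dur\'an, Muschietti, Russ and Tchamitchian \cite{DMRT} proved that \eqref{div} can be solved with $|u|\le V\|f\|_\infty$, for some integrable weight $V$, exactly when the geodesic distance to a point is integrable. They also related the solvability of \eqref{div} to Poincar\'e inequalities.

\medskip

We prove that the linear problem decides the nonlinear one. The opening question has a positive answer if and only if \eqref{div} is solvable in $L^2$ for all bounded $f$ of mean zero, or equivalently if and only if
\[
\int_\Omega|g-g_\Omega|\le C\|\nabla g\|_{L^2(\Omega)},
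\]
where $g_\Omega$ is the mean of $g$. If velocities are measured in $L^p$, $1\le p<\infty$, the gradient has to be measured in the dual norm. For $p=1$ the condition is that of \cite{DMRT}. Their weighted estimate also has a nonlinear form: a single weight $V\in L^p(\Omega)$ serves as a speed limit under which generalized flows perform all rearrangements.

These facts follow from a two-sided estimate of the distance from the identity to any rearrangement, with constants that do not depend on $\Omega$. Join each particle to its destination by a random curve, ignoring time and incompressibility. Measure in $L^p$ both the lengths of the curves and the traffic they create. The distance is comparable to the least possible sum of these two norms. As a further consequence, when Lebesgue measure is doubling on $\Omega$, Shnirelman's inequality with power $1$ holds if and only if $\Omega$ supports a Poincar\'e inequality on all balls. In particular it holds on Lipschitz domains and on uniform domains.

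Our upper bounds concern generalized flows, and classical flows that are smooth for $t<1$ and converge almost everywhere as $t\to1$. We do not claim them for isotopies that are smooth up to $t=1$. For those they are false in general, for instance in a disc \cite{ER}. The lower bounds apply to such isotopies as well.

\medskip

The proof has three main steps. A duality argument produces the curves from the Poincar\'e inequality. The curves are then used as pipes, filled with fluid that is displaced and afterwards put back, which makes the motion exactly incompressible. Finally, a random choice of thin pipes yields a speed limit depending only on position, under which the motion can be made smooth.

Several ingredients have antecedents. Traffic intensities and their duality with conformal metrics appear in \cite{CJS,ADS}. The time change and the random delay of Section \ref{sgen} are close to arguments of \cite{ADS}. Pipes subject to capacity and time constraints are used on the cube in \cite{SZ1,SZ2}. Permutations of small cubes and the sampling of trajectories go back to \cite{Sh1,Sh2}. The two-sided estimate is a continuous analogue of the ``congestion plus dilation'' theorem for packet routing \cite{LMR}.

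\medskip

Section \ref{smain} states the characterization and derives it from the two-sided estimate. That estimate is proved in Section \ref{sgen} for generalized flows and in Section \ref{ssmooth} for classical flows. Section \ref{sshn} treats Shnirelman's inequality, and Section \ref{sex} gives examples.

\section{Invertibility of the divergence and rearrangements of finite energy}\label{smain}

After a dilation we assume that $|\Omega|=1$. We fix $p\in[1,\infty)$ and define $q$ by $\frac1p+\frac1q=1$. Unless otherwise stated, $C$ depends only on $n$ and $p$. We write $d(x)=\dist(x,\partial\Omega)$.

A \emph{rearrangement} is a measure-preserving map $h:\Omega\to\Omega$, not necessarily invertible. A field $v$ is \emph{admissible} if it is smooth and divergence-free on $[0,1)\times\Omega$, and its restriction to $[0,T]\times\Omega$ has compact support for each $T<1$. It \emph{reaches} $h$ if its flow $X_t$ tends to $h$ almost everywhere as $t\to1$. Taking infima over such fields, set
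\[
D(h)=\inf\int_0^1\|v(t,\cdot)\|_p\,dt,\qquad D^*(h)=\inf\Big\|\sup_{t<1}|v(t,\cdot)|\Big\|_p .
\]
Let $\SD$ be the group of time-one maps of divergence-free fields in $C_c^\infty((0,1)\times\Omega)$.

A \emph{path} is a continuous map $\gamma:[0,1]\to\Omega$ of finite length $\ell(\gamma)$. A \emph{plan} is a positive measure on $\Omega\times\Omega$ whose two marginals are at most Lebesgue measure $dx$. It is \emph{doubly stochastic} if both are equal to $dx$. An example is $\pi_h=(\id,h)_\#dx$. A \emph{routing} of a plan $\pi$ is a measure $Q$ on paths under which $(\gamma(0),\gamma(1))$ has distribution $\pi$. A \emph{generalized flow} for a doubly stochastic plan $\pi$ is a routing $\eta$ by absolutely continuous paths under which $\gamma(t)$ has distribution $dx$ for every $t$. We put
\[
A(\eta)=\Big(\int\!\!\int_0^1|\dot\gamma|^p\,dt\,d\eta\Big)^{1/p},\qquad \delta(\pi)=\inf_\eta A(\eta).
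\]

Let $E$ be the space of bounded locally Lipschitz functions on $\Omega$ with gradient in $L^q$. A field $u\in L^p$ \emph{solves} \eqref{div} if $\int u\cdot\nabla g=-\int fg$ for all $g\in E$. For continuous $w\ge0$ on $\Omega$, let $\dist_w(x,y)$ be the infimum of $\int_\gamma w\,ds$ over the paths from $x$ to $y$, and set
\[
S=\sup_{\|w\|_q\le1}\int_\Omega\int_\Omega\dist_w(x,y)\,dx\,dy .
\]
A similar quantity is used for graphs in \cite{BLR}. When $p=1$, $S$ is the mean value of the geodesic distance $\dist_\Omega$.

\begin{theo}\label{main}
For every bounded domain $\Omega$, the following are equivalent.
\begin{itemize}
\item[$(i)$] There is $V\in L^p(\Omega)$ such that, for every $f\in L^\infty(\Omega)$ of mean zero, \eqref{div} has a solution with $|u|\le V\|f\|_\infty$.
\item[$(ii)$] For every $f\in L^\infty(\Omega)$ of mean zero, \eqref{div} has a solution in $L^p$.
\item[$(iii)$] There is $C_\Omega$ such that $\|g-g_\Omega\|_1\le C_\Omega\|\nabla g\|_q$ for all $g\in E$.
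\item[$(iv)$] $S<\infty$.
\item[$(v)$] $D(h)<\infty$ for every rearrangement $h$.
\item[$(vi)$] $D$ is bounded on $\SD$.
\item[$(vii)$] $D(h)\to0$ as $\|h-\id\|_p\to0$.
\item[$(viii)$] $\delta(\pi)<\infty$ for every doubly stochastic plan $\pi$.
\item[$(ix)$] There is $V\in L^p(\Omega)$ such that every doubly stochastic plan has a generalized flow with $|\dot\gamma(t)|\le V(\gamma(t))$ almost everywhere.
\end{itemize}
Moreover, $\sup_hD(h)$, $\sup_hD^*(h)$ and $\sup_\pi\delta(\pi)$ all lie between $S/2$ and $CS$.
\end{theo}

For $p=1$, the equivalence of $(i)$--$(iv)$ is essentially \cite[Theorem 2.1]{DMRT}. For general $p$, that of $(ii)$ and $(iii)$ is a standard duality. The point of the theorem is that these linear conditions imply $(v)$--$(ix)$.

The \emph{traffic} of a routing $Q$ is the measure $i_Q$ defined by $\int\varphi\,di_Q=\int\!\int_\gamma\varphi\,ds\,dQ$. We identify it with its density, and set $\|i_Q\|_p=\infty$ if it has none. The \emph{cost} of a plan is
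\[
c(\pi)=\inf\{|Q|:\ Q\text{ is a routing of }\pi\},\qquad |Q|=\Big(\|i_Q\|_p^p+\int\ell^p\,dQ\Big)^{1/p}.
\]

\begin{theo}\label{formula}
On every bounded domain, for every doubly stochastic plan $\pi$ and every rearrangement $h$,
\begin{gather}
\tfrac12c(\pi)\le\delta(\pi)\le18\,c(\pi),\label{fgen}\\
\tfrac12c(\pi_h)\le D(h)\le D^*(h)\le C\,c(\pi_h).\label{fsmooth}
\end{gather}
\end{theo}

The lower bounds are immediate. A generalized flow $\eta$ is a routing. Its traffic is absolutely continuous by incompressibility, and H\"older's inequality bounds both $\|i_\eta\|_p$ and $\|\ell\|_{L^p(\eta)}$ by $A(\eta)$. The trajectories of a field $v$ that reaches $h$ form a routing of $\pi_h$, with traffic $\int_0^1|v(t,x)|\,dt$ and lengths $\int_0^1|v(t,X_t(x))|\,dt$. Minkowski's inequality applies to both.

The upper bounds are proved in Sections \ref{sgen} and \ref{ssmooth}. In the rest of this section we study the cost and deduce Theorem \ref{main}.

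\subsection{First properties of the cost}

An \emph{$\eps$-grid} is a locally finite partition of $\Omega$ into half-open dyadic cubes, called \emph{cells}, of side at most $\eps$ and with closures in $\Omega$. One obtains it by subdividing Whitney cubes. The \emph{matrix} of a plan $\pi$ is the family $\pi(a\times b)$, indexed by pairs of cells. The matrix of $h$ is that of $\pi_h$.

We first estimate the traffic of a random segment. Let $0<s\le r$. Let $Z,Z'$ be independent random points of $B(y,Cs)$ and $B(y,Cr)$, with densities at most $Cs^{-n}$ and $Cr^{-n}$. Then $(1-t)Z+tZ'$ lies in $B(y,C(s+tr))$ and has density at most $C(s+tr)^{-n}$. Since $|Z-Z'|\le Cr$, integration in $t$ shows that the traffic of $[Z,Z']$ at $x$ is at most
\begin{equation}\label{segment}
C\,(s+|x-y|)^{1-n}.
\end{equation}

\begin{lem}\label{pipe}
Let $\gamma$ be a path of length at most $\ell$ from a cell $a$ to a cell $b$ of an $\eps$-grid. Let $s\le\ell$ be smaller than the sides of $a$ and $b$, and such that the closed $2s$-neighbourhood of $a\cup\gamma\cup b$ lies in $\Omega$. There is a random polygon in this neighbourhood whose endpoints are independent and uniform in $a$ and $b$. It consists of two end segments of length at most $C\eps$, and of a middle part of length at most $6\ell$ lying within $2s$ of $\gamma$. Its traffic is at most $CP_{\gamma,s}$, where
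\[
P_{\gamma,s}(x)=s^{1-n}\one_{\{\dist(x,\gamma)\le2s\}}+\sum_{j=0,1}(s+|x-\gamma(j)|)^{1-n}\one_{\{|x-\gamma(j)|\le\sqrt n\,\eps\}} .
\]
\end{lem}

\begin{proof}
Choose points $\gamma(0)=y_1,\dots,y_k=\gamma(1)$ on $\gamma$ with $|y_j-y_{j+1}|\le s$ and $k$ minimal. Then $k-1\le2\ell/s$. Also $|y_i-y_j|>s$ when $|i-j|\ge2$, so the balls $B(y_j,2s)$ have bounded overlap. Join independent uniform points of $a,B(y_1,s),\dots,B(y_k,s),b$, and apply \eqref{segment} to each segment.
\end{proof}

If $X,Y$ are maps from a finite measure space to $\Omega$ whose joint distribution is a plan, we write $c(X,Y)$ for the cost of that plan. It is symmetric in $X$ and $Y$.

\begin{lem}\label{basic}
\begin{itemize}
\item[$(a)$] $c(X,Z)\le c(X,Y)+c(Y,Z)$.
\item[$(b)$] If a plan $\pi$ is a countable sum of plans $\pi_k$, then $\sum c(\pi_k)^p\le c(\pi)^p$ and $c(\pi)\le\sum c(\pi_k)$.
\item[$(c)$] If the matrices of $\pi$ and $\pi'$ for an $\eps$-grid agree off the diagonal, then $c(\pi)\le c(\pi')+C\eps$.
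\item[$(d)$] Let $K\subset\Omega$ be compact. Plans $\pi$ carried by $K\times K$ have finite cost, and this cost tends to $0$ as $\int|x-y|\,d\pi\to0$.
\end{itemize}
\end{lem}

\begin{proof}
$(a)$ Disintegrate two routings with respect to their endpoints. Given $(X,Y,Z)$, draw one path from each and concatenate them. Traffics and lengths add, and Minkowski's inequality applies.

$(b)$ Adding routings gives the second inequality. For the first, split a routing $Q$ of $\pi$ into $Q_k=\frac{d\pi_k}{d\pi}(\gamma(0),\gamma(1))\,Q$, and use $\sum i_{Q_k}^p\le i_Q^p$.

$(c)$ A plan with diagonal matrix has cost at most $C\eps$. Indeed, join $x$ to $y$ through an independent uniform point of their cell $a$. By \eqref{segment}, the traffic on $a$ is at most $C|a|\,|a|^{(1-n)/n}\le C\eps$. Next, the off-diagonal parts of $\pi$ and $\pi'$ can be coupled so that their first points lie in the same cell, and so do their second points. Now use $(a)$ and $(b)$.

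$(d)$ Fix an $\eps$-grid. Replace $\pi$ on each $a\times b$ by the uniform measure of the same mass. Lemma \ref{pipe}, $(b)$ and $(c)$ give
\[
c(\pi)\le C\eps+\sum_{a\ne b}C_{ab}\,\pi(a\times b)^{1/p},
\]
where the sum runs over the finitely many cells meeting $K$, and $C_{ab}$ does not depend on $\pi$. For $a\neq b$, the mass $\pi(a\times b)$ tends to $0$ with $\int|x-y|\,d\pi$, because the marginals are at most $dx$ and $|\partial a|=0$. Since $\eps$ is arbitrary, $(d)$ follows.
\end{proof}

\subsection{A dual formula}

For continuous $w\ge0$, define
\[
F_w(x,y)=\inf\Big\{\ell(\gamma)^p+p\int_\gamma w\,ds:\ \gamma\text{ is a path from $x$ to $y$}\Big\}.
\]
Prolonging paths by short segments shows that $F_w$ is locally Lipschitz, with
\begin{equation}\label{HJ}
|\nabla_xF_w|\le p\,w(x)+p\,F_w^{1/q}.
\end{equation}

\begin{pro}\label{dual}
For every plan $\pi$,
\begin{equation}\label{eqdual}
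c(\pi)^p=\sup_w\Big\{\int F_w\,d\pi-(p-1)\int_\Omega w^q\Big\},
\end{equation}
where $w$ ranges over the nonnegative continuous functions in $L^q$. For $p=1$ the last term is omitted and one requires $w\le1$, so that $c(\pi)=2\int\dist_\Omega d\pi$. In particular, $c$ is lower semicontinuous for the weak convergence of plans.
\end{pro}

\begin{proof}
Call $J$ the supremum. Young's inequality $pwi\le i^p+(p-1)w^q$ gives $J\le c(\pi)^p$.

For the converse, assume first that $\pi$ has compact support, so that $c(\pi)<\infty$. In $L^p\times\R$, consider the pairs $(i,t)$ such that $i\ge i_Q$ and $t\ge\int\ell^p\,dQ$ for some routing $Q$ of $\pi$. They form a nonempty convex set, disjoint from the open convex set $\{\|i\|_p^p+t<c(\pi)^p\}$. Separate the two sets by a linear form. The second set projects onto $L^p$ and is unbounded below in $t$, so the form can be normalized as $p\int wi+t$ with $w\in L^q$. The first set is stable under increase of $i$, so $w\ge0$. Computing the supremum of the form on the second set, we get $w\le1$ if $p=1$, and
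\begin{equation}\label{sep}
\int\ell^p\,dQ+p\int wi_Q\ge c(\pi)^p+(p-1)\int w^q
\end{equation}
for every routing $Q$ of $\pi$ with $|Q|<\infty$.

We now regularize $w$. For $0<\eps<\frac12$ and $|z|<1$, the map $T_z(x)=x+\eps d(x)z$ sends $\Omega$ into $\Omega$ and changes distances by a factor between $1-\eps$ and $1+\eps$. Let $w_\eps(x)$ be the mean of $w(T_zx)$ over $z$, that is, the mean of $w$ on $B(x,\eps d(x))$. It is continuous, and $\|w_\eps\|_q\le(1-\eps)^{-n/q}\|w\|_q$.

Cover the support of $\pi$ by finitely many small sets. On each of them use one nearly optimal path, prolonged by short segments. This gives a routing $Q$ whose paths have bounded length, stay in a compact subset of $\Omega$, and satisfy
\[
\ell(\gamma)^p+p\int_\gamma w_\eps\,ds\le F_{w_\eps}(\gamma(0),\gamma(1))+\eps .
\]
Choose $z$ uniformly in the unit ball. Replace a path $\gamma$ from $x$ to $y$ by $[x,T_zx]$, followed by $T_z\circ\gamma$ and $[T_zy,y]$. Its new length is at most $(1+\eps)\ell(\gamma)+C\eps$. The end segments have traffic at most $C\eps$, since the marginals of $\pi$ are at most $dx$. The traffic $i'$ of the middle parts satisfies $\int\varphi\,di'\le(1+\eps)\int\varphi_\eps\,di_Q$ for all $\varphi\ge0$; in particular it is a bounded function. Hence \eqref{sep} applies to the new routing, and as $\eps\to0$,
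\begin{align*}
c(\pi)^p+(p-1)\int w^q&\le(1+o(1))\int F_{w_\eps}\,d\pi+o(1)\\
&\le(1+o(1))\Big(J+(p-1)\int w^q\Big)+o(1).
\end{align*}
Thus $c(\pi)^p\le J$.

For a general plan with $J<\infty$, let $\pi_k$ be its restriction to $K_k\times K_k$, where the compact sets $K_k$ increase to $\Omega$. The numbers $c(\pi_k)^p$ increase and are at most $J$. By Lemma \ref{basic}$(b)$, $c(\pi_l-\pi_k)^p\le c(\pi_l)^p-c(\pi_k)^p$ for $l>k$. So we can choose a subsequence for which $\sum_jc(\pi_{k_{j+1}}-\pi_{k_j})$ is as small as we wish. Subadditivity then gives $c(\pi)\le J^{1/p}$.
\end{proof}

\subsection{From the Poincar\'e inequality to a bound on the cost}

The quantity $S$ involves only the traffic. The next proposition shows that it also controls the $p$-th moment of the lengths.

\begin{pro}\label{diam}
We have $S\le c(dx\otimes dy)$, and $c(\pi)\le CS$ for every plan $\pi$.
\end{pro}

\begin{proof}
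If $Q$ is a routing of $dx\otimes dy$, then $\iint\dist_w\le\int wi_Q$. This proves the first assertion. For $p=1$, the second follows from Proposition \ref{dual} by averaging $\dist_\Omega(x,x')\le\dist_\Omega(x,y)+\dist_\Omega(y,x')$ over $y$.

Let $p>1$ and $S<\infty$. Fix $w$ as in \eqref{eqdual} and $\lambda>\|w\|_q$. There is $y$ with $\int\dist_{w+\lambda}(x,y)\,dx\le2\lambda S$. For $x$ in a set of measure at least $\frac12$, some path from $x$ to $y$ therefore has $\int_\gamma(w+\lambda)\,ds\le5\lambda S$. On this set,
\[
F:=F_w(\cdot,y)\le M:=(5S)^p+5p\lambda S .
\]
Put $G=\min((F-M)_+,N)$ and $I=M+\int G$. By \eqref{HJ}, $|\nabla G|$ is at most the continuous function $\tilde w=pw+p(G+M)^{1/q}$. Since $G$ vanishes on a set of measure at least $\frac12$,
\[
\int G\le\iint|G(x)-G(x')|\,dx\,dx'\le S\|\tilde w\|_q\le pS\lambda+pS\,I^{1/q}.
\]
Young's inequality gives $I\le C(S^p+\lambda S)$. Letting $N\to\infty$, we get the same bound for $\int F$. Finally $F_w(x,x')\le2^{p-1}(F(x)+F(x'))$. We let $\lambda$ decrease to $\|w\|_q$ and obtain
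\[
\int F_w\,d\pi-(p-1)\int w^q\le CS^p+CS\|w\|_q-(p-1)\|w\|_q^q\le CS^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{formula}]
Clearly $(i)$ implies $(ii)$. Under $(ii)$, the set $\{g-g_\Omega:\ g\in E,\ \|\nabla g\|_q\le1\}$ is weakly bounded in $L^1$. It is therefore bounded, which is $(iii)$.

Assume $(iii)$. Fix a ball $B\subset\Omega$ and let $\|w\|_q\le1$. Applying $(iii)$ to truncations of $\dist_w(\cdot,y)$ gives
\[
\int_\Omega\dist_w(x,y)\,dx\le\frac1{|B|}\Big(\int_B\dist_w(x,y)\,dx+C_\Omega\Big).
\]
By \eqref{segment}, the mean of the right side over $y\in B$ is bounded independently of $w$. The triangle inequality gives $(iv)$.

Assume $(iv)$. Proposition \ref{diam} and Theorem \ref{formula} give $(v)$, $(vi)$, $(viii)$ and the upper bounds by $CS$. Let $Q^0$ be a routing of $dx\otimes dy$ with $|Q^0|<\infty$. Define $u$ by
\[
\int u\cdot\varphi=\int f(\gamma(0))\int_\gamma\varphi\cdot d\gamma\;dQ^0 .
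\]
Then $|u|\le i_{Q^0}\|f\|_\infty$. If $g\in E$, almost every path has zero length in the set where $g$ is not differentiable. Hence $\int u\cdot\nabla g=\iint f(x)(g(y)-g(x))\,dx\,dy=-\int fg$, and $(i)$ holds.

For $(vii)$ and $(ix)$ we pass through a random intermediate point, as in \cite{VB}. Let $(X,Y)$ have distribution $\pi$, and let $Z$ be independent and uniform. The distribution of $(X,Z)$ is $\rho(x)\,dx\otimes dy$ with $\rho\le1$, and $\rho(\gamma(0))Q^0$ is a routing of it. By dominated convergence its cost tends to $0$ with $\int\rho$. The same holds for $(Y,Z)$. So plans of small mass have uniformly small cost. Split $\pi_h$ into its restriction to $K\times K$ and a remainder of mass at most $2|\Omega\setminus K|$. Lemma \ref{basic}$(d)$ and \eqref{fsmooth} then give $(vii)$.

Since $\Omega$ and $\Omega\times\Omega$ are isomorphic measure spaces, there are rearrangements $h_1,h_2$ with $(h_1,h_2)_\#dx=dx\otimes dy$. By \eqref{fsmooth}, they are reached by fields bounded by one function $V_0\in L^p$. Follow the first flow backwards and the second forwards. This is a generalized flow for $dx\otimes dy$ with speed limit $2V_0$. When $\pi$ is doubly stochastic, use it to go from $X$ to $Z$ and then from $Z$ to $Y$. We obtain $(ix)$ with $V=4V_0$.

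It remains to show that each of $(v)$--$(ix)$ makes $c(dx\otimes dy)$, and hence $S$, finite. Condition $(ix)$ implies $(viii)$, to which \eqref{fgen} applies. Under $(v)$, use $c(h_1,h_2)\le c(\pi_{h_1})+c(\pi_{h_2})$.

For $(vi)$ and $(vii)$, note that the plans $\pi_\varphi$, $\varphi\in\SD$, are weakly dense among doubly stochastic plans. Indeed, let $U$ be a finite union of cells of an $\eps$-grid with $|U|>1-\eps$. There is a rearrangement $h$, equal to the identity off $U$, with $\pi_h(a\times b)\ge\pi(a\times b)$ for all cells $a,b\subset U$. Such plans $\pi_h$ tend to $\pi$ as $\eps\to0$. They have finite cost, so each $h$ is an almost everywhere limit of elements of $\SD$ by \eqref{fsmooth}.

Lower semicontinuity now gives $c(dx\otimes dy)\le2\sup_{\SD}D$. This settles $(vi)$ and, with \eqref{fgen}, the lower bounds by $S/2$. Under $(vii)$, it shows that $\frac1k\,dx\otimes dy+(1-\frac1k)\pi_\id$ has finite cost for large $k$. Lemma \ref{basic}$(b)$ concludes.
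\end{proof}

\section{Construction of generalized flows}\label{sgen}

We prove the upper bound in \eqref{fgen}. The main step turns a bound on the time average of the density into exact incompressibility, without changing the endpoints. We use the notation $A(Q)$ for any routing by absolutely continuous paths.

\begin{lem}\label{conveyor}
Let $Q$ be a routing of a doubly stochastic plan $\pi$ by absolutely continuous paths, and let $\mu_t$ be the distribution of $\gamma(t)$. Assume that $\bar\mu:=\int_0^1\mu_t\,dt\le2\,dx$. Then $\pi$ has a generalized flow $\eta$ with $A(\eta)\le9A(Q)$. Its paths consist of rests and of finitely many pieces of paths of $Q$, run forwards or backwards nine times faster.
\end{lem}

\begin{proof}
Since $\mu_0=\mu_1=dx$, there is a random pair of paths $\gamma,\tilde\gamma$, each of distribution $Q$, with $\tilde\gamma(0)=\gamma(1)$. Extend them by constants outside $[0,1]$, and let $\Gamma:[0,2]\to\Omega$ be their concatenation. Let $s$ be independent and uniform in $[0,1]$. For $t\in[0,3]$, define the \emph{cargo} and the \emph{helper} by
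\[
\alpha(t)=\gamma(t-s),\qquad
\beta(t)=\begin{cases}\gamma(s+t),&0\le t\le1,\\ \tilde\gamma(s+t-2),&1\le t\le2,\\ \Gamma(s+3-t),&2\le t\le3.\end{cases}
\]
The cargo goes from $\gamma(0)$ to $\gamma(1)$. The helper describes a loop based at $\gamma(s)$. Their distributions at time $t$ are as follows.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c}
&\alpha(t)&\beta(t)\\ \hline
0\le t\le1&(1-t)\,dx+\int_0^t\mu_r\,dr&t\,dx+\int_t^1\mu_r\,dr\\
1\le t\le2&(t-1)\,dx+\int_{t-1}^1\mu_r\,dr&(2-t)\,dx+\int_0^{t-1}\mu_r\,dr\\
2\le t\le3&dx&\bar\mu
\end{array}
\]
In each row the sum is $dx+\bar\mu$.

Define a random loop $\lambda$. With probability $\frac12$ it is $\beta$. Otherwise it is a constant path, distributed according to the probability measure $2\,dx-\bar\mu$. Then $\lambda(0)=\lambda(3)$ is uniform, and for all $t\in[0,3]$,
\begin{equation}\label{incomp}
\tfrac13\,\mathrm{law}(\alpha(t))+\tfrac23\,\mathrm{law}(\lambda(t))=dx .
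\end{equation}

Divide $[0,9]$ into three periods of length $3$, and choose one at random. During that period the particle follows $\alpha$. During each of the other two it follows a copy of $\lambda$, conditioned to be based at its position $\alpha(0)$ or $\alpha(3)$. These positions are uniform, so the loops keep the distribution of $\lambda$. By \eqref{incomp}, the particle is uniformly distributed at all times. Its endpoints have distribution $\pi$.

The expectations of $\int_0^3|\dot\alpha|^p$, $\int_0^3|\dot\beta|^p$ and $\int_0^3|\dot\lambda|^p$ are $A(Q)^p$, $2A(Q)^p$ and $A(Q)^p$. After rescaling time to $[0,1]$, we get $A(\eta)^p=3\cdot9^{p-1}A(Q)^p$.
\end{proof}

Let now $Q$ be a routing of $\pi$ with $|Q|<\infty$, and let $i$ be a finite nonnegative Borel representative of its traffic. Run each nonconstant path at speed $\ell(\gamma)+i(x)$, where $x$ is the current point. This takes time at most $1$, and the particle then rests. Call $Q'$ the new routing.

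For $\varphi\ge0$, the integral of $\varphi(\gamma(t))$ over all paths and all times of motion is
\[
\int\!\!\int_\gamma\frac{\varphi}{\ell(\gamma)+i}\,ds\,dQ\le\int_\Omega\varphi .
\]
The times of rest also contribute at most $\int\varphi$. So $Q'$ satisfies the hypothesis of Lemma \ref{conveyor}. Taking $\varphi=i^p$ and using Minkowski's inequality, we find $A(Q')\le\|\ell\|_{L^p(Q)}+\|i\|_p\le2|Q|$. This proves \eqref{fgen}.

\section{Construction of smooth flows}\label{ssmooth}

The upper bound in \eqref{fsmooth} follows by iteration from an approximate statement.

\begin{pro}\label{approx}
Let $h$ be a rearrangement with $c(\pi_h)<\infty$, and let $\eps>0$. There is a divergence-free field $v\in C_c^\infty((0,1)\times\Omega)$, with time-one map $\varphi$, such that
\[
\Big\|\sup_t|v(t,\cdot)|\Big\|_p\le C(c(\pi_h)+\eps),\qquad c(\pi_{h\circ\varphi^{-1}})\le C\eps .
\]
\end{pro}

We first deduce \eqref{fsmooth}. Put $c_0=c(\pi_h)$ and $h_0=h$. We may assume $0<c_0<\infty$, because $\|h-\id\|_p\le c_0$. The proposition gives fields $v_k$, with time-one maps $\varphi_k$, such that $h_k=h_{k-1}\circ\varphi_k^{-1}$ satisfies
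\[
c(\pi_{h_k})\le4^{-k}c_0,\qquad\Big\|\sup_t|v_k|\Big\|_p\le C4^{-k}c_0 .
\]
Run these fields in succession, the $k$-th one $2^k$ times faster. The resulting field is admissible, and the supremum in time of its modulus has $L^p$ norm at most $Cc_0$. So almost every trajectory has finite length, and converges as $t\to1$. The limit is $h$, since $\|\varphi_k\circ\dots\circ\varphi_1-h\|_p=\|\id-h_k\|_p\to0$.

\medskip

To prove Proposition \ref{approx}, we show that a generalized flow obeying a continuous speed limit can be imitated by smooth flows. We then produce such a speed limit from an arbitrary routing.

\subsection{From a speed limit to a smooth flow}

Here a \emph{bijection} is a rearrangement that is invertible modulo null sets. Bijections form a topological group for convergence in measure. We use freely that two sets of equal measure are isomorphic as measure spaces.

For a function $V\ge0$, let $\cR(V)$ be the closure in this group of the time-one maps of divergence-free fields $v\in C_c^\infty((0,1)\times\Omega)$ with $|v(t,x)|\le V(x)$. Concatenation in time gives
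\begin{equation}\label{concat}
\cR(\lambda V)\circ\cR(\mu V)\subset\cR((\lambda+\mu)V),\qquad\lambda,\mu>0 .
\end{equation}

Let $\cA$ be a finite family of disjoint half-open dyadic cubes with closures in $\Omega$, and let $U$ be their union. Let $r_a$ be the side of $a$, and put $r_\cA=\sum_ar_a\one_a$. All bijections below are the identity off $U$.

\begin{lem}\label{incell}
A bijection that preserves each cube of $\cA$ belongs to $\cR(Cr_\cA)$.
\end{lem}

\begin{proof}
The cubes can be treated simultaneously, so by scaling we consider the unit cube. The permutations, by translations, of the $N^n$ subcubes of side $1/N$ become dense as $N=2^j\to\infty$ \cite{Ha}. Each such permutation is a product of at most $(2n-1)N$ rounds of disjoint exchanges of neighbouring subcubes \cite{ACG}. By \eqref{concat}, it suffices to approximate one exchange by flows of speed at most $C/N$ supported in the two subcubes.

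An exchange is a half-turn of the union of the two subcubes, followed by a half-turn of each. Up to a linear change of variables, we must therefore approximate the map $(x_1,x_2,x'')\mapsto(-x_1,-x_2,x'')$ of $[-1,1]^n$ with bounded speed.

Let $H=(x_1^{2k}+x_2^{2k})^{1/k}$. The field $(-\partial_2H,\partial_1H,0)$ is bounded on $\{H<1\}$, uniformly in $k$. Since $H$ is homogeneous of degree $2$, all its orbits have the same period, namely the area of $\{H\le1\}$ in the plane, which is at most $4$. By symmetry, the half-period map is the half-turn. Multiply the field by a cutoff function of $(H,x'')$ with compact support in $(0,1)\times(-1,1)^{n-2}$. It remains divergence-free. Let the cutoff increase to $1$ and $k\to\infty$.
\end{proof}

We need two remarks. First, if bijections $h,h'$ have the same matrix for $\cA$, then
\begin{equation}\label{same}
h'=\sigma'\circ h\circ\sigma,\qquad\text{where $\sigma,\sigma'$ preserve each cube.}
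\end{equation}
Indeed, take $\sigma$ mapping each $a\cap h'^{-1}(b)$ onto $a\cap h^{-1}(b)$.

Second, suppose that the mass $|U|$ is divided into finitely many \emph{parcels}. Suppose that each is assigned a cube at the times $0,\dots,N$, so that every cube $a$ always holds mass $|a|$. At each time, partition the cubes among the parcels. We obtain bijections $h_1,\dots,h_N$ which perform the successive moves, and whose composition takes each parcel from its first cube to its last.

Call two cubes \emph{adjacent} if their closures share an $(n-1)$-dimensional piece.

\begin{lem}\label{short}
Assume that adjacent cubes of $\cA$ have sides in ratio at most $2$. Let $h$ be a bijection with matrix $(m_{ab})$. Assume that whenever $m_{ab}>0$, one can go from $a$ to $b$ in at most $n$ steps between adjacent cubes of $\cA$. Then $h\in\cR(Cr_\cA)$.
\end{lem}

\begin{proof}
\emph{Step 1.} Assume that, for $a\ne b$, $m_{ab}$ vanishes unless $a$ and $b$ are adjacent, and that $m_{ab}\le\kappa|a|$ for a small $\kappa=\kappa(n)$. By \eqref{same} and Lemma \ref{incell}, it suffices to find one flow of speed at most $Cr_\cA$ with this matrix.

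The \emph{core} of $a$ is the set of its points at distance at least $r_a/10$ from $\partial a$. Fix a standard bump $\chi_a$ of integral $1$ inside each core. Let $a,b$ be adjacent, with a common face of side $r$. Choose coordinates in which this face lies in $\{x_n=0\}$ and $a$ lies below it. In the concentric face of side $r/2$, choose two disjoint discs, one for $(a,b)$ and one for $(b,a)$.

Let $\psi\ge0$ be a bump of integral $1$ in the first disc. Let $\zeta$ be a cutoff equal to $1$ on $[-r/4,r/4]$ and supported in $[-r/2,r/2]$. The divergence of the jet $\psi(x')\zeta(x_n)e_n$ is supported inside the two cores, with integrals $1$ and $-1$. Adding smooth fields supported in the cores, we obtain $u_{ab}$ with $\dv u_{ab}=\chi_a-\chi_b$. There are finitely many configurations up to similarity, so $|u_{ab}|\le Cr^{1-n}$. Outside the cores, the jets have disjoint supports.

The field $u=\sum_{a\ne b}m_{ab}u_{ab}$ is divergence-free, because $\sum_bm_{ab}=\sum_bm_{ba}$. For small $\kappa$ it satisfies $|u|\le r_\cA/40$. A trajectory that crosses a face during $[0,1]$ therefore stays outside the cores, in one jet, with constant velocity $m_{ab}\psi(x')e_n$. So the volume carried from $a$ to $b$ in unit time is exactly $m_{ab}$.

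\emph{Step 2.} In general we proceed in $L$ stages, where $L=L(n)$ is large. At each stage, for each pair $a\ne b$, a new cargo of mass $m_{ab}/L$ goes from $a$ to $b$ along a chain $a=a_0,\dots,a_k=b$ of adjacent cubes, $k\le n$. For $1\le l<k$, set aside in $a_l$ a helper parcel of the same mass. The cargoes and helpers of one stage occupy a fraction at most $C/L$ of each cube, so they can be chosen disjoint.

In the first move, each cargo goes to $a_1$, and the helper of $a_l$ goes to $a_{l+1}$. The effect on the masses is that of sending $m_{ab}/L$ from $a$ to $b$ for all pairs, so each cube keeps its mass. In move $l+1$, for $1\le l<k$, the cargo, now in $a_l$, is exchanged with the helper of $a_l$, now in $a_{l+1}$. At the end of the stage all cargoes have arrived and all helpers are back.

For large $L$, each of these at most $nL$ moves satisfies the assumptions of Step 1. We conclude by the remark on parcels, \eqref{concat} and \eqref{same}.
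\end{proof}

\begin{lem}\label{smoothing}
Fix a grid, a compact set $K$, and a finite union $U$ of cells containing a neighbourhood of $K$. Let $V$ be continuous and positive on $\overline U$. Let $\eta$ be a generalized flow for a plan $\pi$, whose nonconstant paths stay in $K$ and satisfy $|\dot\gamma|\le V(\gamma)$. Then some bijection in $\cR(CV\one_U)$ has the same matrix as $\pi$.
\end{lem}

\begin{proof}
Let $\tau=1/N$. Let $\cA$ consist of the maximal dyadic cubes $a\subset U$ with $r_a\le16\tau\inf_aV$. For large $N$, uniform continuity of $V$ gives the following facts. The family $\cA$ refines the cells of $U$, and
\[
7\tau V(x)\le r_a\le16\tau V(x)\qquad(x\in\overline a).
\]
Cubes at distance at most $r_a$ from $a$ have sides between $r_a/2$ and $2r_a$, since the ratios are powers of $2$. A path located at $x\in a$ moves by at most $\frac32\tau V(x)<r_a/4$ in time $\tau$. Changing one coordinate at a time, we reach its new cube from $a$ in at most $n$ steps between adjacent cubes.

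Group the paths in $U$ into parcels, according to the cubes that they occupy at the times $k\tau$. By Lemma \ref{short}, each of the $N$ resulting bijections belongs to $\cR(Cr_\cA)\subset\cR(C\tau V\one_U)$. Their composition has the matrix of $\pi$, and \eqref{concat} concludes.
\end{proof}

\subsection{From a routing to a speed limit}

The speed $\ell(\gamma)+i(x)$ of Section \ref{sgen} depends on the particle as well as on its position. To remove this dependence, we gather the paths of length about $\ell$ into pipes so thin that their own traffic is about $\ell$. We use Rosenthal's inequality \cite{Ro}: independent random variables $\xi_j\ge0$ satisfy
\begin{equation}\label{ros}
\E\Big(\sum\xi_j\Big)^p\le C\Big(\sum\E\xi_j\Big)^p+C\sum\E\xi_j^p .
\end{equation}
Its two terms will correspond to the two terms of $|Q|^p$.

\begin{lem}\label{limit}
Let $Q$ be a routing of a doubly stochastic plan with $|Q|<\infty$, and fix an $\eps$-grid. There exist a splitting $Q=Q_0+Q_1$ into positive measures, a routing $Q'$ of another doubly stochastic plan, a compact set $K\subset\Omega$ and a continuous function $V\ge\eps$ on $\R^n$ such that:
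\begin{itemize}
\item[$(a)$] $|Q_1|\le\eps$ and $\|V\|_{L^p(\Omega)}\le C(|Q|+\eps)$;
\item[$(b)$] the plans of $Q_0$ and $Q'$ have the same matrix off the diagonal;
\item[$(c)$] $i_{Q'}\le V$, and the nonconstant paths of $Q'$ stay in $K$ and satisfy $\int_\gamma ds/V\le1$.
\end{itemize}
\end{lem}

\begin{proof}
\emph{Step 1: truncation.} Sort the nonconstant paths into countably many classes $e$. A class is determined by the first cell $a_e$, the last cell $b_e$, the power of two $\ell_e$ with $\ell_e/2<\ell(\gamma)\le\ell_e$, and the integer part of $1/\dist(\gamma,\partial\Omega)$. View $e$ as a directed edge from $a_e$ to $b_e$, of weight $Q(e)$. These weights have finite sum. They are \emph{balanced}: at each cell the incoming and outgoing weights are equal.

Such a system of weights is a countable sum of weighted directed cycles. To see this, enumerate the cycles and subtract in turn the largest possible multiple of each. The remainder is balanced, and its support contains no cycle. Suppose that this support contains an edge from $a$ to $b$. No edge leaves the set of cells accessible from $b$. By balance, no edge enters that set. So $a$ is accessible from $b$, which gives a cycle, a contradiction.

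Keep finitely many cycles. This defines balanced weights $M_e\le Q(e)$, and from now on we consider only the finitely many $e$ with $M_e>0$. Put $Q_e=\frac{M_e}{Q(e)}Q|_e$, $Q_0=\sum Q_e$ and $Q_1=Q-Q_0$. By dominated convergence, $|Q_1|\le\eps$ if enough cycles are kept.

\emph{Step 2: random pipes.} For a large integer $N$, define $\mu_e$ and $s_e$ by
\[
\mu_e=M_e/N=\ell_e\,s_e^{n-1}.
\]
Draw independent paths $\gamma_{e,j}$, $1\le j\le N$, of distribution $Q_e/M_e$. Replace each by the random polygon of Lemma \ref{pipe} with $s=s_e$, and give this polygon the mass $\mu_e$. For large $N$ the lemma applies, and all polygons stay in one compact set $K\subset\Omega$. Since the weights are balanced, adding constant paths gives a routing $Q'$ of a doubly stochastic plan. It satisfies $(b)$, and $i_{Q'}\le CW$, where
\[
W=\sum_{e,j}\xi_{e,j},\qquad\xi_{e,j}=\mu_eP_{\gamma_{e,j},s_e}.
\]

We estimate $\E\|W\|_p^p$ by \eqref{ros}. We have $\xi_{e,j}\le3\ell_e$ and $\int\xi_{e,j}\le C\mu_e(\ell_e+\eps)$. Hence
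\[
\sum_{e,j}\int\E\xi_{e,j}^p\le C\sum_eM_e\ell_e^{p-1}(\ell_e+\eps)\le C(|Q|^p+\eps^p).
\]
If $\dist(x,\gamma)\le2s$ and $\ell(\gamma)\ge s$, then $\gamma$ has length at least $s$ in $B(x,3s)$. Together with the bound on the marginals of the plan of $Q_0$, this gives
\[
\E W(x)\le\sum_es_e^{-n}\int_{B(x,3s_e)}i_{Q_e}+2\int_{|z|\le\sqrt n\,\eps}|z|^{1-n}\,dz .
\]
The last term is $C\eps$. As $N\to\infty$, the finite sum converges in $L^p$ to $|B(0,3)|\,i_{Q_0}$. So for large $N$, some choice of the paths $\gamma_{e,j}$ has $\|W\|_p\le C(|Q|+\eps)$. Fix this choice.

The function $W$ is bounded and upper semicontinuous. Choose a continuous $W'\ge W$ with $\|W'\|_{L^p(\Omega)}\le\|W\|_p+\eps$, and put $V=C_1(W'+\eps)$. On the middle part of a polygon of class $e$, which has length at most $6\ell_e$, we have $V\ge C_1\ell_e$. On its end segments, which have length at most $C\eps$, we have $V\ge C_1\eps$. Thus $(a)$ and $(c)$ hold for large $C_1=C_1(n)$.
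\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Apply Lemma \ref{limit} to a routing $Q$ of $\pi_h$ with $|Q|\le c(\pi_h)+\eps$. Call $\pi_0,\pi_1$ the plans of $Q_0,Q_1$.

Run the paths of $Q'$ at speed $V$, and then let them rest. By $(c)$, this takes time at most $1$, and $\bar\mu\le(i_{Q'}/V+1)\,dx\le2\,dx$. Lemma \ref{conveyor} gives a generalized flow with speed limit $9V$, whose nonconstant paths stay in $K$. Lemma \ref{smoothing} then gives a finite union $U$ of cells and a bijection in $\cR(CV\one_U)$ whose matrix agrees with that of $\pi_0$ off the diagonal.

Since $\pi_0\le\pi_h$, we can choose sets $E_{ab}\subset a\cap h^{-1}(b)$ of measure $\pi_0(a\times b)$, for $a\ne b$. Let $h'$ be a bijection, equal to the identity off $U$, which maps each $E_{ab}$ into $b$ and the rest of $a$ into $a$. Then $h'\in\cR(CV\one_U)$, by \eqref{same}, Lemma \ref{incell} and the inequality $V\ge\eps$.

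If $h'$ moves $x$ to another cell, then $h'(x)$ and $h(x)$ lie in the same cell. So for $a\ne b$, the plan $(h',h)_\#dx$ gives to $a\times b$ the mass
\[
|a\cap h^{-1}(b)|-|E_{ab}|=\pi_1(a\times b).
\]
By Lemma \ref{basic}$(c)$, $c(h',h)\le|Q_1|+C\eps\le C\eps$.

Finally, $h'$ is the limit in measure of time-one maps $\varphi_k$ of fields bounded by $CV\one_U$. They are all the identity off $U$, so $c(\varphi_k,h')\to0$ by Lemma \ref{basic}$(d)$. For large $k$, we get $c(\pi_{h\circ\varphi_k^{-1}})=c(\varphi_k,h)\le C\eps$.
\end{proof}

Theorems \ref{formula} and \ref{main} are now proved.

\section{Shnirelman's inequality and Poincar\'e inequalities on balls}\label{sshn}

Condition $(vii)$ of Theorem \ref{main} is a qualitative form of Shnirelman's inequality. We now consider the sharp form. For $p=1$, Theorem \ref{formula} and Proposition \ref{dual} show that $D(h)$ is comparable to $\int\dist_\Omega(x,h(x))\,dx$ on every domain. For $p>1$, the inequality restricts the geometry of $\Omega$.

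In this section a \emph{ball} is a set $B=B_\Omega(x,r)=B(x,r)\cap\Omega$ with $x\in\Omega$, and $\Lambda B=B_\Omega(x,\Lambda r)$. We call $\Omega$ \emph{doubling} if $|2B|\le C|B|$ for all balls. Constants may now depend on $\Omega$.

\begin{theo}\label{shn}
Let $1<p<\infty$ and let $\Omega$ be doubling. The following are equivalent.
\begin{itemize}
\item[$(i)$] There is $C$ such that $D(h)\le C\|h-\id\|_p$ for all $h\in\SD$.
\item[$(ii)$] There is $C$ such that $D^*(h)\le C\|h-\id\|_p$ for all rearrangements $h$.
\item[$(iii)$] There are $C,\Lambda\ge1$ such that, for all balls $B$ of radius $r$ and all locally Lipschitz $g$,
\begin{equation}\label{PI}
\frac1{|B|}\int_B|g-g_B|\le Cr\Big(\frac1{|\Lambda B|}\int_{\Lambda B}|\nabla g|^q\Big)^{1/q}.
\end{equation}
\end{itemize}
\end{theo}

\begin{proof}
Clearly $(ii)$ implies $(i)$.

Assume $(i)$. By \eqref{fsmooth}, the weak density shown in the proof of Theorem \ref{main}, and lower semicontinuity,
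\begin{equation}\label{shplan}
c(\pi)\le C\Big(\int|x-y|^p\,d\pi\Big)^{1/p}
\end{equation}
for doubly stochastic plans. It extends to all plans by Lemma \ref{basic}$(b)$. Indeed, the average of $\pi$ and its transpose becomes doubly stochastic after adding a measure on the diagonal.

Let $B'\subset B$ be balls of radii $r/2$ and $r$, and let $m',m$ be medians of $g$ on them. There are sets $Y'\subset B'$ and $Y\subset B$, both of measure $\mu=|B'|/2$, with $|g(x)-g(y)|\ge|m-m'|$ on $Y\times Y'$. By \eqref{shplan}, the plan $\mu^{-1}\one_{Y\times Y'}\,dx\,dy$ has a routing with $|Q|\le C_1r\mu^{1/p}$. At least half of its mass consists of paths of length at most $2C_1r$. These stay in $\Lambda B$, where $\Lambda=1+2C_1$. Hence
\[
\frac\mu2|m-m'|\le\int_{\Lambda B}|\nabla g|\,i_Q\le C_1r\mu^{1/p}\|\nabla g\|_{L^q(\Lambda B)} .
\]
By doubling, $|m-m'|$ is bounded by the right side of \eqref{PI}.

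Now fix a ball $B$ of radius $r$, with median $m$, and a point $x\in B$. Apply this bound to $B\subset B_\Omega(x,2r)$ and to the successive balls $B_k(x)=B_\Omega(x,2^{1-k}r)$. Since $g$ is continuous,
\[
|g(x)-m|\le Cr\sum_{k\ge0}2^{-k}\Big(\frac1{|\Lambda B_k(x)|}\int_{\Lambda B_k(x)}|\nabla g|^q\Big)^{1/q}.
\]
Average over $x\in B$, using H\"older's inequality, Fubini's theorem and doubling. This gives \eqref{PI} with $2\Lambda+1$ in place of $\Lambda$.

\medskip

Assume $(iii)$. We use the theorem of Keith and Zhong \cite{KZ}: on a complete doubling metric measure space, if \eqref{PI} holds for Lipschitz functions with an exponent $q>1$, then it holds for them with some exponent $q_0\in[1,q)$. We apply it to $\overline\Omega$ with the measure $\one_\Omega\,dx$.

Let $M$ be the maximal operator over balls, and put $M_tw=(Mw^t)^{1/t}$. By the usual telescoping argument \cite[Section 3]{HK2}, \eqref{PI} with exponent $t$ implies
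\begin{equation}\label{haj}
|g(x)-g(y)|\le C|x-y|\big(M_t|\nabla g|(x)+M_t|\nabla g|(y)\big).
\end{equation}
Let $g$ be locally Lipschitz with $\nabla g\in L^q$. By \eqref{haj} with $t=q$, it agrees with a $C\lambda$-Lipschitz function $g_\lambda$ outside the set $\{M_q|\nabla g|>\lambda\}$. This set has measure $o(\lambda^{-q})$ as $\lambda\to\infty$. So $\nabla g_\lambda\to\nabla g$ in $L^q$, and $g_\lambda\to g$ almost everywhere. Fatou's lemma, applied to $\int_B\int_B|g_\lambda(x)-g_\lambda(y)|$, shows that $g$ satisfies \eqref{PI} with exponent $q_0$. It therefore satisfies \eqref{haj} with $t=q_0$.

Let $w$ be as in \eqref{eqdual}, and put $G=M_{q_0}w$, so that $\|G\|_q\le C\|w\|_q$. Given $x\ne y$ and $\lambda>G(x)+G(y)$, apply \eqref{haj} to $g=\dist_{w+\lambda}(x,\cdot)$. We obtain a path from $x$ to $y$ with $\int_\gamma(w+\lambda)\,ds\le C\lambda|x-y|$. Its length is at most $C|x-y|$. Consequently
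\[
F_w(x,y)\le C|x-y|^p+C|x-y|\,(G(x)+G(y)).
\]
Integrate against a plan $\pi$. The inequalities of H\"older and Young, with \eqref{eqdual}, give \eqref{shplan}. Then \eqref{fsmooth} gives $(ii)$.
\end{proof}

\section{Examples}\label{sex}

We say that $\Omega$ has \emph{finite $L^p$ diameter} when the conditions of Theorem \ref{main} hold. If they hold for $p=2$, Brenier's least action problem in $\overline\Omega$, with the measure $\one_\Omega\,dx$, has a competitor of finite action for all endpoint data. His compactness argument \cite{Br} then gives a minimizer among generalized flows in $\overline\Omega$.

\subsection{The case of John, H\"older and uniform domains}

On John domains and on strongly H\"older domains, \eqref{div} is solvable for bounded data with a bounded weight \cite[Section 5]{DMRT}. These domains therefore have finite $L^p$ diameter for every $p<\infty$. This includes outward cusps of any power type.

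Uniform domains are doubling and satisfy \eqref{PI} with every exponent \cite{BS}. So the sharp Shnirelman inequality of Theorem \ref{shn} holds on them for all $1<p<\infty$. This covers all bounded Lipschitz domains and the von Koch snowflake.

\subsection{The case of $s$-John domains}

A domain is $s$-John, $s\ge1$, if each point can be joined to a fixed centre by a path which, in its arc-length parametrization, satisfies $d(\gamma(t))\ge\kappa t^s$, with $\kappa>0$ independent of the point.

\begin{cor}
Let $1<p<\infty$. All bounded $s$-John domains of $\R^n$ have finite $L^p$ diameter if and only if
\[
s\le1+\frac p{(p-1)(n-1)} .
\]
For the kinetic energy in three dimensions, the condition is $s\le2$.
\end{cor}

\begin{proof}
The condition reads $q\ge(s-1)(n-1)$. When it holds, $s$-John domains satisfy $\|g-g_\Omega\|_q\le C_\Omega\|\nabla g\|_q$ \cite{HK,KM}. Hence they satisfy condition $(iii)$ of Theorem \ref{main}. Conversely, by \cite{HHV}, for $s>1$ and each $\lambda\in[n-1,n)$ there is an $s$-John domain on which $(iii)$ fails if
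\[
1<q<\frac{s(n-1)-\lambda+1}{n-\lambda+1}.
\]
The right side tends to $(s-1)(n-1)$ as $\lambda\to n$.
\end{proof}

\subsection{A topological ball of infinite diameter}

Attach to a face of a cube a sequence of disjoint cubic rooms of sides $r_k=2^{-k}$, $k\ge3$. Join the $k$-th room to the cube by a corridor of length $r_k$ and width $2^{-k^2}$. The domain is homeomorphic to a ball, and its geodesic distance is bounded. So it has finite $L^1$ diameter.

Let $g_k$ be equal to $1$ on the $k$-th room, affine on its corridor, and $0$ elsewhere. Then $\|g_k-(g_k)_\Omega\|_1$ is comparable to $2^{-kn}$, while $\|\nabla g_k\|_q\le2^{k-k^2(n-1)/q}$. Condition $(iii)$ of Theorem \ref{main} thus fails for every $q<\infty$. For every $p>1$, some rearrangement of this domain cannot be reached with finite $L^p$ length. The group $\SD$ has infinite diameter, also for Arnold's distance defined by smooth isotopies. In particular, Shnirelman's theorem for the cube does not extend to all topological balls of bounded geodesic diameter.

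\end{document}
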